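# Sharp stability and sharp trace inequalities outside convex sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp quantitative form of the isoperimetric and capillary inequalities outside convex sets. It holds in every dimension, for every convex surface tension and every continuous wall energy in the partial-wetting range. The stability constant depends only on the dimension. For $d\ge3$ this is new even for the Choe–Ghomi–Ritoré inequality. We also prove that the Escobar trace inequality, and the whole family of sharp Sobolev inequalities with a trace constraint, hold outside every convex set with the constants of the half-space. Both results come from an elementary "peeling" argument.

## 1. Introduction

Let $d\ge2$. An *obstacle* is a closed convex set $O\neq\mathbb R^d$ with nonempty interior. A *drop* is a set $E\subset\mathbb R^d\setminus O$ of finite perimeter and finite volume. Its free and wetted surfaces are $\Sigma=\partial^*E\setminus O$ and $\Gamma=\partial^*E\cap\partial O$. We write $\mathcal H=\mathcal H^{d-1}$ and, for a function $f$ on the unit sphere $\mathbb S$,
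$$\int_\Sigma f=\int_\Sigma f(\nu_E)\,d\mathcal H,\qquad \int_\Gamma f=\int_\Gamma f(\nu_O)\,d\mathcal H .$$
Here $\nu_E,\nu_O$ are outer normals, so $\nu_O=-\nu_E$ a.e. on $\Gamma$. Balls $B_r$ are closed and centred at the origin.

Let $W$ be any convex body, with support function $h_W$. Let $\sigma\in C(\mathbb S)$ satisfy the partial-wetting condition $-h_W(-n)<\sigma(n)<h_W(n)$. The capillary energy is
$$\mathcal E(E)=\int_\Sigma h_W-\int_\Gamma\sigma .$$
On a flat wall with normal $n$, the optimal shape is the Winterbottom cap
$$K(n)=W\cap\{\xi\cdot n\ge\sigma(n)\}.$$
Its *base* is $W\cap\{\xi\cdot n=\sigma(n)\}$. Put $m=\min_n|K(n)|\in(0,|W|)$. The assertion that no convex obstacle is better than the best flat wall is
$$\mathcal E(E)\ge d\,m^{1/d}|E|^{1-1/d}.\tag{1.1}$$

### Previous results

For $W=B_1$ and $\sigma=0$, (1.1) is the theorem of Choe, Ghomi and Ritoré [CGR]. Its equality case for nonsmooth obstacles is due to Fusco and Morini [FM]. Fusco, Julin, Morini and Pratelli [FJMP] proved (1.1), with equality cases, for $W=B_1$ and constant $\sigma\in(-1,1)$.

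Carrero, Quaas and Zuniga [CQZ] treated arbitrary $W$ when $d=2$ and $\sigma(n)=\lambda h_W(-n)$ with $-1<\lambda\le0$. They also proved stability with a universal constant. They left open positive adhesion, higher dimensions, and the position of the approximating cap relative to the obstacle. The recent preprint [A] proves (1.1) in all dimensions when $h_W$ is a norm and $\sigma=\lambda h_W$ with $|\lambda|<1$.

Stability is known on a flat wall [PP, KS, CPP], and for planar obstacles in the settings of [CQZ] and [MNPR]. To our knowledge, no stability estimate outside general convex obstacles was known for $d\ge3$, even for the inequality of [CGR].

### New results

**Theorem 1.** *Inequality (1.1) holds for all $d,W,\sigma,O,E$ as above. If $|E|>0$, equality holds if and only if, up to a null set, $E=x_0+tK(n)$ with $t>0$ and $|K(n)|=m$, and the base of this cap lies in a face of $O$ with outer normal $n$.*

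We claim no novelty for Theorem 1 in the settings of [CGR, FM, FJMP, CQZ, A]. The new cases are non-symmetric tensions and wall energies unrelated to the tension.

Our main result is the following. By dilating $E$ and $O$, we may normalize $|E|=m$.

**Theorem 2 (sharp stability).** *Let $|E|=m$ and $\mathcal E(E)=dm(1+\delta)$.*

**(a)** *There are $n\in\mathbb S$ and $x_0\in\mathbb R^d$ such that*
$$|E\,\triangle\,(x_0+K(n))|\le C\sqrt\delta\,m,\qquad |K(n)|\le(1+C\delta)\,m,\tag{1.2}$$
*where $C$ depends only on $d$.*

**(b)** *Let $\eta\in(0,\frac12]$, $m\le(1-\eta)|W|$ and $\delta\le\delta_0(d,\eta)$. Then (1.2) holds with $C=C(d,\eta)$ for a cap whose base lies in a supporting hyperplane of $O$ with outer normal $n$. In particular, the cap does not overlap the obstacle. Moreover,*
$$\int_\Gamma|\nu_O-n|\,d\mathcal H\le C'\delta,\tag{1.3}$$
*where $C'$ depends only on $W$, $m$ and $\eta$.*

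No constant depends on the obstacle. The rates $\sqrt\delta$ in (1.2) and $\delta$ in (1.3) are optimal. Part (b) addresses the localization question of [CQZ]. Their example of a ball far from the wall, with $\sigma\to-1$, shows that the dependence on $\eta$ cannot be removed.

For the last result let $1<p<d$, $p^*=\frac{dp}{d-p}$ and $p^\sharp=\frac{(d-1)p}{d-p}$. For a half-space $\mathbb H$ and $T\geq0$, put
$$\Phi(T)=\inf\big\{\|\nabla u\|_{L^p(\mathbb H)}:\ \|u\|_{L^{p^*}(\mathbb H)}=1,\ \|u\|_{L^{p^\sharp}(\partial\mathbb H)}=T\big\}.$$
This problem was solved by Carlen and Loss [CL] for $p=2$ and by Maggi and Neumayer [MN] in general. One has $\Phi(T)\ge Q_{d,p}T$, where $Q_{d,p}$ is the sharp half-space trace constant of Escobar [Es], Beckner [Be] and Nazaret [Na].

**Theorem 3.** *Let $O$ be an obstacle, $\Omega=\mathbb R^d\setminus O$, and let $u$ be a compactly supported Lipschitz function on $\mathbb R^d$. If $\|u\|_{L^{p^*}(\Omega)}=1$, then*
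$$\|\nabla u\|_{L^p(\Omega)}\ge\Phi\big(\|u\|_{L^{p^\sharp}(\partial O)}\big).$$
*In particular, without normalization, $\|\nabla u\|_{L^p(\Omega)}\ge Q_{d,p}\|u\|_{L^{p^\sharp}(\partial O)}$.*

By concentration at a boundary point, no Lipschitz domain satisfies a better inequality [MN, Corollary 1.3]. So Theorem 3 is sharp for every obstacle and every value of the trace. Symmetrization combined with [CGR] gives the weaker bound $\|\nabla u\|_{L^p(\Omega)}\ge\min\Phi$; see [ChL] for capillary variants of that bound.

### Method

For a polyhedral obstacle we cut the drop along the facet hyperplanes, one after another. Each time, we cut a parallel cap of the same volume from what remains of $W$. We apply Wulff's inequality to each pair of pieces, and the artificial interfaces cancel. What is left of $W$ is a *convex* body $Z$, and $h_Z$ appears as a wall energy.

Since $Z$ is convex, $h_Z\ge\sigma$, which gives (1.1). Moreover, $h_Z$ cannot be close to $\sigma$ in two different directions, which leads to stability.

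Matching parallel cuts go back to the proof of the Brunn–Minkowski inequality by Hadwiger and Ohmann [HO]. Using a truncated Wulff body as a new Wulff body is the standard device on a flat wall, and is central in [CQZ].

## 2. Preliminaries

We use standard facts on sets of finite perimeter from [AFP].

**Wulff's inequality.** For a convex body $K$ and a set $F$ of finite perimeter and volume, let $P_K(F)=\int_{\partial^*F}h_K(\nu_F)\,d\mathcal H$. This is unchanged when $K$ is translated, since $\int_{\partial^*F}\nu_F\,d\mathcal H=0$. Figalli, Maggi and Pratelli [FMP, Theorem 1.1] proved that, if $|F|=|rK|>0$,
$$P_K(F)\ge d|K|^{1/d}|F|^{1-1/d}\Big(1+c(d)\min_x\frac{|F\triangle(x+rK)|^2}{|F|^2}\Big).$$
For $r\le1$, a translate of $rK$ lies in $K$. This gives the following form.

**(Q)** *If $0<|F|\le|K|$ and $P_K(F)\le d(1+\beta)|F|$ with $\beta\le1$, then $|K|\le(1+C(d)\beta)|F|$, and $|F\triangle(x+K)|\le C(d)\sqrt\beta\,|F|$ for some $x$.*

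**Quantiles.** For $0\le v\le|W|$, let $\tau_v(n)$ be the unique $t\in[-h_W(-n),h_W(n)]$ with $|W\cap\{\xi\cdot n\ge t\}|=v$. It is continuous in $(v,n)$ and decreasing in $v$. Also $\tau_0=h_W$ and $\sigma\le\tau_m$. If $Z\subset W$ is a convex body, the half-space $\{\xi\cdot n>h_Z(n)\}$ misses $Z$. Hence
$$|Z|=|W|-v\quad\Longrightarrow\quad h_Z\ge\tau_v.\tag{2.1}$$

**Affine invariance.** Extend functions on $\mathbb S$ one-homogeneously. For $A$ invertible and $b\in\mathbb R^d$, replace $E,O,W,\sigma$ by $AE$, $AO$, $AW+b$ and $\nu\mapsto\sigma(A^T\nu)+b\cdot\nu$. Support functions and the $\tau_v$ transform like $\sigma$.

A difference $f$ of two such functions becomes $f\circ A^T$. Therefore $\int_\Gamma f$, the energy, and all volumes are multiplied by $|\det A|$. Ratios of two such differences at corresponding normals are unchanged.

**Lemma 2.1 (approximation).** *Given $O$ and $E$, there are polytopes $O_j$ and drops $E_j$ outside $O_j$ such that $|E_j\triangle E|\to0$, $\operatorname{dist}(\cdot,O_j)\to\operatorname{dist}(\cdot,O)$ locally uniformly, and*
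$$\int_{\Sigma_j}f\to\int_\Sigma f,\qquad\int_{\Gamma_j}f\to\int_\Gamma f\qquad\text{for all }f\in C(\mathbb S).$$

*Proof.* Since $|E|<\infty$, there are radii $R\to\infty$ for which the part of $\partial^*(E\cap B_R)$ on $\partial B_R$ has measure tending to zero. Replace $(E,O)$ by $(E\cap B_R,O\cap B_{2R})$. By a diagonal argument, we may thus assume that $O$ is compact.

Take polytopes $O_j\downarrow O$ and put $E_j=E\setminus O_j$. Then $\Sigma_j=\Sigma\setminus O_j$ increases to $\Sigma$. Since $D1_{E_j}\rightharpoonup D1_E$, the measures $\mu_j=\nu_{O_j}\mathcal H|_{\Gamma_j}$ converge weakly to $\mu=\nu_O\mathcal H|_\Gamma$. Since $D1_{O_j}\rightharpoonup D1_O$, the measures $\mu_j'=\nu_{O_j}\mathcal H|_{\partial O_j\setminus\Gamma_j}$ converge weakly to $\mu'=\nu_O\mathcal H|_{\partial O\setminus\Gamma}$. Their total variations satisfy
$$\|\mu_j\|+\|\mu_j'\|=\mathcal H(\partial O_j)\to\mathcal H(\partial O)=\|\mu\|+\|\mu'\|.$$
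By lower semicontinuity of both terms, $\|\mu_j\|\to\|\mu\|$. Reshetnyak's continuity theorem [AFP, Theorem 2.39] completes the proof. ∎

## 3. Peeling

Write $J_O(E;W,f)=\int_\Sigma h_W-\int_\Gamma f$. By a polyhedron we mean an obstacle that is a finite intersection of half-spaces.

**Lemma 3.1 (splitting).** *Let $O\subset O'$ be polyhedra, $E$ a drop outside $O$, $V\subset W$ convex bodies, and $f\in C(\mathbb S)$. Then*
$$J_O(E;W,f)\ge J_{O'}(E\setminus O';W,h_V)+J_O(E\cap O';V,f)+\int_{\Gamma\cap\partial O'}(h_V-f).$$

*Proof.* We compare the surface densities of the two sides, $\mathcal H$-a.e.

Outside $O'$ they agree. In $\operatorname{int}O'\setminus O$ we use $h_W\ge h_V$. On $\Gamma\cap\operatorname{int}O'$ both equal $-f$. On $\Gamma\cap\partial O'$ we have $\nu_O=\nu_{O'}$, and $E\cap O'$ has density zero. So the right side has density $-h_V+(h_V-f)=-f$, like the left side.

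It remains to consider $\partial O'\setminus O$. Let $\nu=\nu_{O'}$, and let $a^+,a^-\in\{0,1\}$ be the outer and inner traces of $1_E$. The left density is $h_W((a^--a^+)\nu)$, and the right density is $(a^--a^+)h_V(\nu)$. The first is at least the second, because $h_V(\nu)\le h_W(\nu)$ and $-h_V(\nu)\le h_V(-\nu)\le h_W(-\nu)$. ∎

**Lemma 3.2 (peeling).** *Let $O$ be a polyhedron, $W$ a convex body, and $E$ a drop with $|E|<|W|$. There is a convex body $Z\subset W$ such that*
$$|Z|=|W|-|E|,\qquad \int_\Sigma h_W-\int_\Gamma h_Z\ge d|E|.$$

*Proof.* Write $O=H_1\cap\dots\cap H_N$ with $H_i=\{x\cdot n_i\le c_i\}$. Put
$$F_0=E,\qquad F_i=F_{i-1}\cap H_i,\qquad E_i=F_{i-1}\setminus H_i .$$
Then $F_N=\emptyset$ and the $E_i$ partition $E$. Starting from $W_0=W$, define
$$W_i=W_{i-1}\cap\{\xi\cdot n_i\le t_i\},\qquad K_i=W_{i-1}\cap\{\xi\cdot n_i\ge t_i\},$$
with $t_i$ chosen so that $|K_i|=|E_i|$. Let $Z=W_N$.

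Since $h_{W_i}\ge h_Z$, Lemma 3.1 with $O'=H_i$ gives
$$J_O(F_{i-1};W_{i-1},h_Z)\ge J_{H_i}(E_i;W_{i-1},h_{W_i})+J_O(F_i;W_i,h_Z).$$
If $|E_i|=0$, the middle term vanishes. Otherwise $h_{K_i}\le h_{W_{i-1}}$ and $h_{K_i}(-n_i)=-t_i=-h_{W_i}(n_i)$. By Wulff's inequality,
$$J_{H_i}(E_i;W_{i-1},h_{W_i})\ge P_{K_i}(E_i)\ge d|E_i|.$$
Sum over $i$. ∎

**Proof of (1.1).** Let $O$ be a polyhedron, $|E|>0$ and $0<v<|W|$. Dilate $E$ and $O$ so that $|E|=v$, and apply Lemma 3.2 and (2.1). Scaling back gives
$$\int_\Sigma h_W-\int_\Gamma\tau_v\ge d\,v^{1/d}|E|^{1-1/d}.\tag{3.1}$$
By continuity this holds for all $v\in[0,|W|]$, and by Lemma 2.1 it holds for all obstacles. Take $v=m$ and use $\sigma\le\tau_m$. ∎

## 4. Two facts about caps

**Lemma 4.1 (normal coordinates).** *Let $\eta\in(0,\frac12]$, and let $H$ be a closed half-space with $0<|W\cap H|\le(1-\eta)|W|$. After an affine change of variables,*
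$$H=\{\xi_d\ge0\},\qquad B_1\subset W,\qquad W\cap\{\xi_d\ge-1\}\subset B_M,$$
*where $M=M(d,\eta)$.*

*Proof.* Write $H=\{\ell\ge0\}$ with $\ell$ affine, $\max_W\ell=1$ and $\min_W\ell=-b$. The dilation of $W\cap H$ by the factor $1+b$ about a maximum point of $\ell$ contains $W$. Hence $b\ge b_0:=(1-\eta)^{-1/d}-1\in(0,1)$.

By John's theorem we may assume that $W'=W\cap\{\ell\ge-b_0\}$ satisfies $B_1\subset W'\subset B_d$. The range of $\ell$ on $W'$ is $[-b_0,1]$. So there are a maximum or minimum point $a$ of $\ell$ on $W'$, and $r\in[b_0/(1+b_0),1]$, with $\ell((1-r)a)=0$.

The ball of radius $r$ about $(1-r)a$ lies in $W'$. Map it onto $B_1$ by a similarity that takes $H$ to $\{\xi_d\ge0\}$. Then $W'\subset B_{2d/r}$. Since $-e_d\in W'$, we have $W\cap\{\xi_d\ge-1\}\subset W'$. ∎

In these coordinates $|W\cap H|$ is comparable to $1$. Every horizontal section of $W$ at height at least $-1$ has area at most $C(d,\eta)$.

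**Lemma 4.2.** *For $\nu\in\mathbb S$ and $t\in\mathbb R$,*
$$\big|B_1\cap\big(\{\xi_d\ge0\}\triangle\{\xi\cdot\nu\ge t\}\big)\big|\ge c(d)\big(|\nu-e_d|+\min\{|t|,1\}\big).$$

*Proof.* Call the left side $X$. Let $Y$ be the volume of the part of $B_1$ between the hyperplanes $\{\xi\cdot\nu=0\}$ and $\{\xi\cdot\nu=t\}$. The volumes of the two caps differ by $Y$, so $X\ge Y\ge c\min\{|t|,1\}$. By the triangle inequality,
$$X+Y\ge|B_1\cap(\{\xi_d\ge0\}\triangle\{\xi\cdot\nu\ge0\})|\ge c|\nu-e_d|.\qquad∎$$

## 5. Proof of Theorem 2

In Sections 5.1 and 5.2, $O$ is a polyhedron, $|E|=m$, and $\delta>0$ is a sufficiently small number with $\mathcal E(E)\le dm(1+\delta)$. Let $Z$ be given by Lemma 3.2, and put
$$\tau=\tau_m,\qquad \varepsilon=h_Z-\sigma .$$
By (2.1) and Lemma 3.2,
$$\sigma\le\tau\le h_Z,\qquad\int_\Gamma\varepsilon\le dm\delta.\tag{5.1}$$

### 5.1. The case $m\ge|W|/2$

Here constants depend only on $d$. Let $L(\nu)=W\cap\{\xi\cdot\nu\le\sigma(\nu)\}$. Choose $n$ minimizing $|Z\triangle L(n)|$, and put $K=K(n)$. We claim that
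$$h_K(-\nu)+\sigma(\nu)\le C\varepsilon(\nu)\qquad\text{for all }\nu\in\mathbb S.\tag{5.2}$$

Fix $\nu$. The claim is affinely invariant. The set $S=W\cap\{\xi\cdot\nu\le\tau(\nu)\}$ has volume $|W|-m\le|W|/2$, so we may use its normal coordinates. Then $\nu=-e_d$ and $\tau(\nu)=0$. Writing $\varepsilon=\varepsilon(\nu)$, we have
$$-\varepsilon\le\sigma(\nu)\le0\le h_Z(\nu)\le\varepsilon .$$
The left side of (5.2) is at most $M$, so we may assume that $\varepsilon$ is small.

Now $Z\subset\{\xi_d\ge-\varepsilon\}$ and $|Z|=|S|$, so $|Z\triangle S|=2|Z\setminus S|\le C\varepsilon$. Also $|S\triangle L(\nu)|\le C\varepsilon$. By the choice of $n$,
$$|S\triangle L(n)|\le|S\triangle Z|+|Z\triangle L(\nu)|\le C\varepsilon .$$
Lemma 4.2 gives $|n+e_d|+|\sigma(n)|\le C\varepsilon$. If $\xi\in K$ and $\xi_d\ge0$, then $|\xi|\le M$, and so
$$\xi_d=-\xi\cdot n+\xi\cdot(n+e_d)\le-\sigma(n)+C\varepsilon\le C\varepsilon .$$
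Thus $h_K(-\nu)\le C\varepsilon$, which proves (5.2).

By (5.1) and (5.2),
$$P_K(E)\le\mathcal E(E)+C\int_\Gamma\varepsilon\le dm(1+C\delta).$$
Since $|K|\ge m$, (Q) gives both estimates in (1.2).

### 5.2. The case $m\le(1-\eta)|W|$

Here constants depend only on $d$ and $\eta$. For small caps, (5.2) does not hold uniformly. Instead we enlarge the obstacle to a nearly flat one, and show that this removes little of the drop.

Let $S(\nu)=W\cap\{\xi\cdot\nu\ge\tau(\nu)\}$ be the cap of volume $m$. Let $D=h_W-\tau>0$ be its height, and put $\theta=1/(2M^d)$. Then $(1+\theta)m\le|W|$, and at every $\nu\in\mathbb S$,
$$\tau-\tau_{(1+\theta)m}\le D,\tag{5.3}$$
$$\tau_v-\tau\ge c\,D\,\frac{m-v}{m}\qquad(0\le v\le m),\tag{5.4}$$
$$D(\nu)\,|S(\nu)\triangle(W\setminus Z)|\le Cm\,\varepsilon(\nu).\tag{5.5}$$

By affine invariance it suffices to check these statements in the normal coordinates of $S(\nu)$. There $\nu=e_d$, $\tau(\nu)=0$, $1\le D(\nu)\le M$ and $|B_1|/2\le m\le|B_M|$.

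- The lower half of $B_1$ has volume at least $\theta m$. This gives $(1+\theta)m\le|W|$ and (5.3).
- The bound on horizontal sections gives $m-v\le C\tau_v(\nu)$, hence (5.4).
- The sets $S(\nu)$ and $W\setminus Z$ have equal volume, and $S(\nu)\cap Z\subset\{0\le\xi_d\le\varepsilon(\nu)\}$. This gives (5.5).

**Step 1: a definite part of $\Gamma$ has good normals.** We have $J_O(E;W,\tau)\le dm(1+\delta)$. Compare this with (3.1) for $v=(1+\theta)m$, using (5.3), and with (3.1) for $v=0$. For small $\delta$ we obtain
$$cm\le dm\big((1+\theta)^{1/d}-1-\delta\big)\le\int_\Gamma D\le dm(1+\delta).\tag{5.6}$$
Define
$$\mathcal N=\{\nu:\varepsilon(\nu)\le\Lambda\delta D(\nu)\},\qquad\Gamma_0=\{x\in\Gamma:\nu_O(x)\in\mathcal N\}.$$
By (5.1), $\int_{\Gamma\setminus\Gamma_0}D\le dm/\Lambda$. We fix $\Lambda=\Lambda(d,\eta)$ so large that
$$\int_{\Gamma_0}D\ge cm.\tag{5.7}$$

**Step 2: deleting the other facets.** Let $O'\supset O$ be the intersection of those facet half-spaces of $O$ whose normals lie in $\mathcal N$. Then $\Gamma\cap\partial O'=\Gamma_0$ up to a null set. Let $E'=E\setminus O'$, with volume $m'$ and with free and wetted surfaces $\Sigma',\Gamma'$ relative to $O'$.

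Lemma 3.2 for $(E',O',W)$ gives a convex body $V\subset W$ with
$$|V|=|W|-m',\qquad J_{O'}(E';W,h_V)\ge dm'.$$
Lemma 3.2 for $(E\cap O',O,V)$ gives a convex body in $V$ of volume $|W|-m$. By (2.1) its support function is at least $\tau$. Hence $J_O(E\cap O';V,\tau)\ge d(m-m')$.

Lemma 3.1 with $f=\tau$ now yields
$$\big[J_{O'}(E';W,h_V)-dm'\big]+\int_{\Gamma_0}(h_V-\tau)\le dm\delta.\tag{5.8}$$
The bracket is nonnegative. By (2.1) and (5.4), $h_V-\tau\ge cD(m-m')/m$. Together with (5.7), this gives
$$m-m'\le C\delta m.\tag{5.9}$$
Also by (5.7) and (5.8), there is $n_*\in\mathcal N$ with $h_V(n_*)-\tau(n_*)\le C\delta D(n_*)$.

**Step 3: the shape of the drop.** Pass to the normal coordinates of $S:=S(n_*)$. Then $n_*=e_d$, $\tau(e_d)=0$, $h_V(e_d)\le C\delta$, and $m$ is comparable to $1$. For $\nu\in\mathcal N$, (5.5) gives $|S(\nu)\triangle S|\le C\delta$. By Lemma 4.2,
$$|\nu-e_d|+|\tau(\nu)|\le C\delta\qquad(\nu\in\mathcal N).\tag{5.10}$$
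For small $\delta$ we also have
$$|\nu-e_d|+|t|\le C\delta\quad\Longrightarrow\quad W\cap\{\xi\cdot\nu\ge t\}\subset B_M.\tag{5.11}$$
Indeed, this convex set contains $e_d$ and misses the section $W\cap\{\xi_d=-1\}\subset B_M$. So it lies in $W\cap\{\xi_d>-1\}$.

Consequently,
$$D(\nu)\le C,\qquad|\sigma(\nu)|\le C\delta,\qquad h_V(\nu)\le C\delta\qquad(\nu\in\mathcal N).\tag{5.12}$$
The first bound follows from $S(\nu)\subset B_M$. The second follows from $0\le\tau-\sigma\le\varepsilon\le\Lambda\delta D$. For the third, let $\xi\in V$. If $\xi\notin S(\nu)$, then $\xi\cdot\nu\le\tau(\nu)\le C\delta$. If $\xi\in S(\nu)$, then $\xi\cdot\nu\le h_V(e_d)+M|\nu-e_d|\le C\delta$.

All facet normals of $O'$ lie in $\mathcal N$. So (5.8) and (5.12) give
$$\int_{\Sigma'}h_W\le dm(1+\delta)+C\delta\,\mathcal H(\Gamma').$$
By (5.10), the divergence theorem and $e_d\in W$,
$$\tfrac12\mathcal H(\Gamma')\le\int_{\Gamma'}\nu_{O'}\cdot e_d\,d\mathcal H=\int_{\Sigma'}\nu_{E'}\cdot e_d\,d\mathcal H\le\int_{\Sigma'}h_W .$$
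For small $\delta$ it follows that
$$\mathcal H(\Gamma')\le C,\qquad\int_{\Sigma'}h_W\le dm+C\delta.\tag{5.13}$$

Since $S\subset B_M$ and $h_S(-e_d)=0$, we have $h_S(-\nu)\le C\delta$ on $\mathcal N$. Using (5.9) and (5.13), we get $P_S(E')\le dm+C\delta\le d(1+C\delta)m'$. By (Q) and (5.9), after translating $E$ and $O$ together,
$$|E'\triangle S|+|E\triangle S|\le C\sqrt\delta.\tag{5.14}$$

**Step 4: the position of the wall.** Let $\pi$ be the nearest-point projection onto $S$. Put
$$\rho=\min\{1,\operatorname{dist}(\cdot,S)\},\qquad X=(1-\rho)\pi+\rho\,e_d .$$
The field $X$ is $C$-Lipschitz, takes values in $S\subset W$, and is the identity on $S$. By (5.14), the divergence theorem, (5.10) and (5.13),
$$dm-C\sqrt\delta\le\int_{E'}\operatorname{div}X\le\int_{\Sigma'}h_W-\int_{\Gamma'}X\cdot\nu_{O'}\,d\mathcal H\le dm+C\delta-\int_{\Gamma'}X_d\,d\mathcal H .$$
Here $X_d=(1-\rho)\pi_d+\rho\ge0$. Also $\Gamma_0\subset\Gamma'$ up to a null set, and $\mathcal H(\Gamma_0)\ge c$ by (5.7) and (5.12). So some $y\in\Gamma_0$ has $X_d(y)\le C\sqrt\delta$. This forces $\operatorname{dist}(y,S)\le C\sqrt\delta$ and $|y_d|\le C\sqrt\delta$.

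Let $n=\nu_O(y)\in\mathcal N$ and $x_0=(y\cdot n-\sigma(n))\,n$. By (5.10)–(5.12),
$$|x_0|\le C\sqrt\delta,\qquad K(n)\subset B_M,\qquad|K(n)\triangle S|\le C\delta .$$
With (5.14), this proves (1.2). The base of $x_0+K(n)$ lies in the hyperplane $\{x\cdot n=y\cdot n\}$, which supports $O$ at $y$.

These conclusions are affinely invariant. Since $B_1\subset W$ in normal coordinates, the distance from $y$ to the cap is at most $C\operatorname{diam}W$ in the original coordinates.

**Step 5: flatness.** Return to the original coordinates. By (5.5), (5.1), (5.6) and $n\in\mathcal N$,
$$\int_\Gamma D(\nu_O)\,|S(\nu_O)\triangle S(n)|\,d\mathcal H\le Cm\int_\Gamma\varepsilon+Cm\delta\int_\Gamma D\le Cm^2\delta .$$
By compactness of $\mathbb S$, we have $D\ge c(W,m)>0$. For the same reason, every hyperplane $\{\xi\cdot n=\tau(n)\}$ contains the centre of a ball in $W$ of radius $c(W,m)$. Lemma 4.2 in that ball gives $|S(\nu)\triangle S(n)|\ge c(W,m)|\nu-n|$. This proves (1.3).

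### 5.3. General obstacles, equality and optimality

*End of the proof of Theorem 2.* If $\delta$ exceeds a positive dimensional constant, (a) is trivial with any minimizing $n$. For polyhedra and small $\delta$, Section 5.2 proves (b). Sections 5.1 and 5.2, the latter with $\eta=\frac12$, together prove (a).

For a general obstacle, take $(E_j,O_j)$ from Lemma 2.1, dilated by factors tending to $1$ so that $|E_j|=m$. Choose positive $\delta_j\to\delta$ with $\mathcal E(E_j)\le dm(1+\delta_j)$. We obtain caps $x_j+K(n_j)$ and, in case (b), contact points $y_j\in\partial O_j$.

For small $\delta$ and large $j$, each cap meets $E$ in volume at least $m/2$. So the $x_j$ are bounded, and hence so are the $y_j$. Pass to a subsequence with $x_j\to x_0$, $n_j\to n$ and $y_j\to y$. Then (1.2) and (1.3) pass to the limit. In case (b), $y\in O\subset\{x\cdot n\le y\cdot n\}$ and $y\cdot n=x_0\cdot n+\sigma(n)$, as required. ∎

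*Equality in Theorem 1.* Normalize $|E|=m$. If $\delta=0$, Theorem 2(b) shows that $E=x_0+K(n)$ with $|K(n)|=m$, and that its base $F$ lies in a supporting hyperplane of $O$ with outer normal $n$. For any such cap, the divergence theorem for $x-x_0$ gives
$$\mathcal E(E)=dm+\big(h_W(-n)+\sigma(n)\big)\,\mathcal H(F\setminus O).$$
The coefficient is positive and $O$ is closed. So equality holds exactly when $F\subset O$. ∎

*Optimality.* Take $W=B_1$, $\sigma=0$ and small $t>0$. A half-ellipsoid on a flat wall, with semiaxes $1+t,(1+t)^{-1},1,\dots,1$, has $\delta=O(t^2)$. Its distance from the family of half-balls is of order $t$. So $\sqrt\delta$ cannot be improved in (1.2).

For the wedge $O=\{x_d\le-t|x_1|\}$ and $E=B_r\setminus O$ with $|E|=m$, both $\delta$ and $\min_n\int_\Gamma|\nu_O-n|\,d\mathcal H$ are of order $t$. So the rate in (1.3) is also optimal.

## 6. Proof of Theorem 3

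We now peel a radial density instead of $W$. On each piece we use the transport argument of [CNV, MV, Na, MN]. The following lemma compares the remaining convex set with a half-space. For $s\ge0$ the argument is that of Landau and Shepp [LS].

**Lemma 6.1.** *Let $s\in\mathbb R$, $\mathbb H=\{\xi_d>s\}$, and let $Z$ be a convex body with $h_Z\ge s$ on $\mathbb S$. Put*
$$\gamma(r)=\mathcal H(\partial B_r\setminus Z)-\mathcal H(\partial B_r\cap\mathbb H).$$
*There is $r_0<\infty$ such that $\gamma\le0$ on $(0,r_0)$ and $\gamma\ge0$ on $(r_0,\infty)$.*

*Proof.* For large $r$ we have $\gamma(r)>0$. For $r\le|s|$ we have $\gamma(r)\le0$: if $s\ge0$ then $B_s\subset Z$, and if $s<0$ then almost all of $\partial B_r$ lies in $\mathbb H$. So it suffices to show that $\gamma(r)>0$ implies $\gamma(r')\ge0$ whenever $|s|<r<r'$.

*Case $s\ge0$.* Let $A_r=\{\omega\in\mathbb S:r\omega\notin Z\}$. The function $\alpha(t)=\arccos(t/r')-\arccos(t/r)$ is nonnegative and increasing on $[0,r]$.

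If $\omega\in A_r$, there is $\nu\in\mathbb S$ with $r\omega\cdot\nu>h:=h_Z(\nu)\ge s$. Let $\omega'$ be within angle $\alpha(s)$ of $\omega$. Its angle with $\nu$ is less than $\arccos(h/r)+\alpha(h)=\arccos(h/r')$, so $\omega'\in A_{r'}$. Thus $A_{r'}$ contains the $\alpha(s)$-neighbourhood of $A_r$.

If $\gamma(r)>0$, then $A_r$ has larger measure than a cap of angular radius $\arccos(s/r)$. By the spherical isoperimetric inequality, $A_{r'}$ has at least the measure of a cap of radius $\arccos(s/r')$. That is, $\gamma(r')\ge0$.

*Case $s<0$.* Let $z=be$ be the point of $Z$ nearest to the origin, with $b\ge0$ and $e\in\mathbb S$. Then $b\le|s|$ and $Z\subset\{(\xi-z)\cdot z\ge0\}$. With $Y_r=\partial B_r\cap\{\xi\cdot e\ge|s|\}$ we have
$$\gamma(r)=\mathcal H(Y_r)-\mathcal H(Z\cap\partial B_r).$$
Let $P:\partial B_{r'}\to\partial B_r$ be the central projection from $z$. By convexity, $P(Z\cap\partial B_{r'})\subset Z\cap\partial B_r$. Since $b\le|s|$, we have $P(Y_{r'})\supset Y_r$.

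Parametrize $\partial B_r$ as $z+(Q_r-c)\omega$, where $\omega\in\mathbb S$, $c=z\cdot\omega$ and $Q_r=\sqrt{c^2+r^2-b^2}$. The area element is $j_r\,d\omega$, where
$$j_r=\frac{r(Q_r-c)^{d-1}}{Q_r},\qquad\partial_c\log j_r=-\frac{d-1}{Q_r}-\frac c{Q_r^2}.$$
Since $Q_r<Q_{r'}$, the Jacobian $j_r/j_{r'}$ of $P$ decreases in $c$ for $c\ge0$.

Both $Z\cap\partial B_{r'}$ and $Y_{r'}$ lie in $\{c\ge0\}$. If $b>0$, then $Y_{r'}$ is a superlevel set of $c$. If $b=0$, the Jacobian is constant. In either case, there is $J_0>0$ such that the Jacobian is at most $J_0$ on $Y_{r'}$ and at least $J_0$ on $(Z\cap\partial B_{r'})\setminus Y_{r'}$. Therefore
$$\gamma(r)\le\mathcal H(P(Y_{r'}))-\mathcal H(P(Z\cap\partial B_{r'}))\le J_0\,\gamma(r').\qquad∎$$

**Proof of Theorem 3.** We may assume $u\ge0$. Let $T=\|u\|_{L^{p^\sharp}(\partial O)}$. If $T=0$, extend $u|_\Omega$ by zero and use that $\Phi(0)$ is the Sobolev constant of $\mathbb R^d$.

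Let $T>0$ and $q=p/(p-1)$. By [MN, Theorem 1.1], $\Phi(T)$ is attained on $\mathbb H=\{\xi_d>s\}$ by a multiple of
$$U(\xi)=(\kappa+|\xi|^q)^{-(d-p)/p},$$
where either $\kappa=1$ and $s\in\mathbb R$, or $\kappa=0$ and $s>0$, or $\kappa=-1$ and $s>1$. Multiply $u$ by a constant so that
$$\int_\Omega u^{p^*}=\int_{\mathbb H}U^{p^*},\qquad\int_{\partial O}u^{p^\sharp}\,d\mathcal H=\int_{\partial\mathbb H}U^{p^\sharp}\,d\mathcal H.\tag{6.1}$$
We must show that $\int_\Omega|\nabla u|^p\ge\int_{\mathbb H}|\nabla U|^p$.

**Step 1: reduction.** Let $a>0$ be the best constant in Young's inequality
$$p^\sharp AB\le aA^p+(d-1)B^q\qquad(A,B\ge0).\tag{6.2}$$
For $B>0$, equality holds when $p^\sharp AB=q(d-1)B^q$. We have
$$(p^\sharp-1)q=p^*,\qquad U^{p^\sharp}=(\kappa+|\xi|^q)^{1-d},\qquad U^{p^*}=(\kappa+|\xi|^q)^{-d}.$$
Hence $A=|\nabla U|$ and $B=U^{p^\sharp-1}|\xi|$ give equality in (6.2). The divergence theorem applies to $U^{p^\sharp}\xi$ on $\mathbb H$, since $q(d-1)>d$, and it yields
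$$a\int_{\mathbb H}|\nabla U|^p-s\int_{\partial\mathbb H}U^{p^\sharp}\,d\mathcal H=\int_{\mathbb H}(d\kappa+|\xi|^q)\,U^{p^*}.$$
By (6.1), it therefore suffices to prove
$$a\int_\Omega|\nabla u|^p-s\int_{\partial O}u^{p^\sharp}\,d\mathcal H\ge\int_{\mathbb H}(d\kappa+|\xi|^q)\,G\tag{6.3}$$
with $G=U^{p^*}$.

We prove (6.3) when $O$ is a polytope, $R>|s|$, and
$$G=U^{p^*}1_{\{\max(s,0)<|\xi|<R\}},\qquad\int_\Omega u^{p^*}=\int_{\mathbb H}G .$$
This $G$ is bounded, radial and compactly supported. The general case follows by intersecting $O$ with a large ball, approximating by polytopes, and letting $R\to\infty$, while multiplying $u$ by constants that tend to $1$.

**Step 2: peeling.** Let $H_i=\{x\cdot n_i\le c_i\}$, $1\le i\le N$, be the facet half-spaces of $O$. The open convex sets
$$\Omega_i=\operatorname{int}(H_1\cap\dots\cap H_{i-1})\setminus H_i$$
partition $\Omega$ up to a null set. Starting from $Z_0=B_R$, define
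$$Z_i=Z_{i-1}\cap\{\xi\cdot n_i\le t_i\},\qquad K_i=Z_{i-1}\cap\{\xi\cdot n_i\ge t_i\},$$
with $t_i$ chosen so that $\int_{K_i}G=\int_{\Omega_i}u^{p^*}$. This is possible because $\int G>\int_{\mathbb H}G$. The convex body $Z=Z_N$ satisfies
$$\int_{\mathbb R^d\setminus Z}G=\int_{\mathbb H}G.\tag{6.4}$$
A half-space that misses $Z$ has at most the $G$-mass of $\mathbb H$. Since $G$ is radial and positive just inside $\partial B_R$, it follows that $h_Z\ge s$. In particular $t_i\ge s$.

**Step 3: transport on each piece.** Put $f=u^{p^\sharp}$, and suppose $u\not\equiv0$ on $\Omega_i$. The Brenier–McCann theorem (see [MN, Section 2]) gives a convex function $\phi$ on $\mathbb R^d$ whose gradient takes values in $K_i$ and pushes $u^{p^*}1_{\Omega_i}$ forward to $G1_{K_i}$. It satisfies $u^{p^*}=G(\nabla\phi)\det\nabla^2\phi$ a.e. in $\Omega_i\cap\{u>0\}$. Moreover $d(\det\nabla^2\phi)^{1/d}\le\Delta\phi$ as measures. Hence
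$$d\int_{K_i}G^{1-1/d}=d\int_{\Omega_i}f\,(\det\nabla^2\phi)^{1/d}\le-\int_{\Omega_i}\nabla f\cdot\nabla\phi+\int_{\partial\Omega_i}f\,\nabla\phi\cdot\nu_{\Omega_i}\,d\mathcal H .$$

The last integral uses the inner $BV$ trace of $\nabla\phi$, which lies in $K_i$. So $\nabla\phi\cdot\nu_{\Omega_i}\le-t_i$ on $\partial H_i$, and $\nabla\phi\cdot\nu_{\Omega_i}\le t_j$ on $\partial H_j$ for $j<i$. By (6.2),
$$-\nabla f\cdot\nabla\phi\le a|\nabla u|^p+(d-1)u^{p^*}|\nabla\phi|^q .$$
Finally, $dG^{1-1/d}-(d-1)|\xi|^qG=(d\kappa+|\xi|^q)G$. Combining these facts,
$$\int_{K_i}(d\kappa+|\xi|^q)G\le a\int_{\Omega_i}|\nabla u|^p-t_i\int_{\partial\Omega_i\cap\partial H_i}f\,d\mathcal H+\sum_{j<i}t_j\int_{\partial\Omega_i\cap\partial H_j}f\,d\mathcal H .$$
This holds trivially when $u\equiv0$ on $\Omega_i$.

**Step 4: summation.** Up to null sets, the face $\partial\Omega_j\cap\partial H_j$ is the disjoint union of the facet $O\cap\partial H_j$ and the faces $\partial\Omega_i\cap\partial H_j$ with $i>j$. So the interior interfaces cancel when we sum over $i$. Since $t_j\ge s$,
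$$\int_{\mathbb R^d\setminus Z}(d\kappa+|\xi|^q)G\le a\int_\Omega|\nabla u|^p-s\int_{\partial O}f\,d\mathcal H .$$
By (6.4) and Lemma 6.1,
$$\int_{\mathbb R^d\setminus Z}(d\kappa+|\xi|^q)G-\int_{\mathbb H}(d\kappa+|\xi|^q)G=\int_0^\infty(r^q-r_0^q)\,G(r)\,\gamma(r)\,dr\ge0 .$$
This proves (6.3), and with it Theorem 3. ∎
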